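\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
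\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\spe}{\operatorname{sp}}

\title{The fiber at infinity of a supersingular twistor line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The twistor families of supersingular K3 surfaces are constructed over the affine line, and Bragg and Lieblich asked for a natural interpretation of their fiber at infinity. We show that the universal twistor family of a supersingular K3 surface $X$ is, near infinity, an algebraic deformation quantization of the Frobenius twist $X^{(1/p)}$. As an application, we identify the limits of the associated families of moduli spaces, in any dimension, with moduli spaces of sheaves on $X^{(1/p)}$, and we determine the limit of an Artin--Tate family of genus one fibrations.
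\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a K3 surface over an algebraically closed field $k$ of odd characteristic $p$, and assume that $X$ is supersingular, i.e.\ of Picard number $22$. Artin \cite{Artin} observed that Brauer classes on $X$ move in families. Bragg and Lieblich \cite[Section 2.2]{BL} constructed a tautological $\mu_p$-gerbe on $X\times\bbA^1$, the \emph{universal twistor family}. Its class
\[
\alpha\in\Br(X\times\bbA^1)
\]
is killed by $p$, and the restrictions $\alpha_t$, $t\in k$, run through the infinite group $\Br(X)$. The other \emph{twistor families} are relative moduli spaces of $\alpha$-twisted sheaves. They are the main tool in the proof of the crystalline Torelli theorem given in \cite{BL}, and in Zou's recent proof that supersingular K3 surfaces of Artin invariant at most $9$ are unirational \cite{Zou}.

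A complex twistor family lives over $\bbP^1$, whereas this construction only gives a family over $\bbA^1$. One knows afterwards, from the Torelli theorem, that the underlying surfaces have a limit at infinity, but this does not explain what the limit parametrizes or what becomes of the Brauer class. In the introduction of \cite{BL}, Bragg and Lieblich write that ``it would be very interesting to find a natural interpretation of the fiber over infinity.'' The purpose of this paper is to give one. We use neither periods nor the Torelli theorem in characteristic $p$.

\subsection{The universal twistor family}

Put $X'=X^{(1/p)}$, and let $F:X'\to X$ be the $k$-linear Frobenius morphism. It has degree $p^2$. Let $h=1/t$ be the coordinate at $\infty\in\bbP^1$. The class $\alpha$ does not extend over $h=0$, even after a finite base change. However, an Azumaya algebra representing it does extend, and it becomes commutative in the limit. The next theorem combines Corollary \ref{cor:twistor} and Proposition \ref{prop:unique}.

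\begin{theorem}\label{thm:main}
There are an open neighborhood $U$ of $\infty$ in $\bbP^1$ and an $\calO_{X\times U}$-algebra $\calA$, locally free of rank $p^2$, such that:
\begin{enumerate}
\item On $X\times(U\setminus\{\infty\})$, the algebra $\calA$ is an Azumaya algebra of class $\alpha$.
\item $\calA/h\calA\cong F_*\calO_{X'}$ as $\calO_X$-algebras.
\item The first non-zero term of the commutator of $\calA$ is a nowhere degenerate Poisson bracket on $X'$.
\end{enumerate}
Any two locally free algebras satisfying (1) and (2) are Morita equivalent over a neighborhood of $\infty$.
\end{theorem}

Thus, $\alpha$-twisted sheaves over $\bbA^1$ and $\calA$-modules over $U$ glue to a family of abelian categories over $\bbP^1$. Its fiber at infinity is the category of untwisted coherent sheaves on $X'$, and the twistor line quantizes the symplectic form of $X'$. Since $X'$ can be any supersingular K3 surface, we get the following.

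\begin{corollary}
Every supersingular K3 surface in odd characteristic admits a deformation quantization that is defined over an algebraic curve and is finite over its center.
\end{corollary}

\begin{remark}
Let us place these statements in context.
\begin{enumerate}
\item Quantizations with large center were introduced by Bezrukavnikov and Kaledin \cite{BK}. Bogdanova, Kubrak, Travkin, and Vologodsky \cite{BKTV} extended them to sheaves of categories over $\bbP^1$, and this is the earlier construction closest to ours. Both papers start from a restricted structure, that is, a section $[\eta]$ of $\Omega^1/d\calO$ with $d\eta$ equal to the symplectic form. This forces the symplectic form into the smallest step of the conjugate filtration, so that a K3 surface with such a structure has Artin invariant $1$ (see \cite{Ogus}). Theorem \ref{thm:main} holds for every Artin invariant. We do not claim that the commutator is of first order in $h$.
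\item Properties (1)--(3) do not depend on the family of surfaces being constant. We prove them in Theorem \ref{thm:order} for every ramified Brauer class of order $p$ on a smooth family of marked supersingular K3 surfaces over a curve.
\end{enumerate}
\end{remark}

\subsection{Twistor families of moduli spaces}

\subsubsection{Arbitrary Mukai vectors}
Let $K=k(t)$. Let $N$ be the lattice of Mukai vectors of $\alpha$-twisted sheaves on $X_{\bar K}$, let $e\in N$ be the vector of a point, and let $N'=\bbZ\oplus\NS(X')\oplus\bbZ$ be the Mukai lattice of $X'$. The following is proved in Lemma \ref{lem:sp} and Theorem \ref{thm:moduli}, where the meaning of stability is made precise.

\begin{theorem}\label{thm:intromoduli}
Passing to the limit defines an isometric embedding $\spe:N\to N'$ of index $p$. Let $v\in N$ be primitive of positive rank, and assume $v\notin\bbZ e+pN$. Let $H$ be a general polarization, and assume that the moduli space $M_K(v)$ of $H$-stable twisted sheaves on $X_K$ is non-empty. Then:
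\begin{enumerate}
\item $M_K(v)$ extends, without base change, to a smooth projective family over a neighborhood of $\infty$, namely to the moduli space of stable $\calA$-modules.
\item The fiber at infinity is the moduli space of stable sheaves on $X'$ with Mukai vector $\spe(v)$.
\end{enumerate}
\end{theorem}

For $v^2=0$, these are twistor families of positive rank in the sense of \cite{BL}. For $v^2>0$, they are families of higher-dimensional symplectic varieties. The vector $e$ gives back the universal family; for the other excluded vectors, see Remark \ref{rem:comparison}.

\subsubsection{Artin--Tate families}
Let $\pi:X\to B=\bbP^1$ be an elliptic fibration with a section. Then $\Br(X)$ is the Tate--Shafarevich group of $\pi$, so $\alpha$ defines a family of genus one fibrations with jacobian $\pi$. This is the \emph{Artin--Tate family} of $\pi$ \cite[Section 4.3]{BL}.

\begin{theorem}\label{thm:AT}
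The generic member of the Artin--Tate family extends to a smooth projective family $\calM$ of K3 surfaces over a neighborhood of $\infty$, such that:
\begin{enumerate}
\item $\calM_\infty\cong X'$.
\item The genus one fibrations extend to a morphism $\calM\to B$, whose restriction to $\calM_\infty$ is $\pi\circ F$. In particular, every fiber acquires multiplicity $p$ in the limit.
\end{enumerate}
\end{theorem}

\begin{convention}
As in \cite{BL}, the prime $p$ is odd. Sheaves are coherent, modules are right modules, and cohomology with coefficients in $\mu_p$ is flat cohomology.
\end{convention}

\section{Generalities}

\subsection{Twisted sheaves on K3 surfaces}\label{sub:twisted}
Let $Y$ be a K3 surface over an algebraically closed field of characteristic $p$. Then $Y$ is simply connected and $H^0(Y,\Omega^1_Y)=0$. If $Y$ is supersingular, then $\NS(Y)$ has discriminant $-p^{2\sigma}$ with $\sigma\le 10$, so the intersection form on $\NS(Y)/p\NS(Y)$ has rank at least $2$. See \cite{Artin} and \cite{RS}.

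Let $\beta\in\Br(Y)$ have order $p$, and choose a $\mu_p$-gerbe representing it. For twisted sheaves and their Chern characters, we refer to \cite{Lieblich} and \cite[Section 4.1]{BL}. The rank of a twisted sheaf $E$ is divisible by $p$. Its Mukai vector is
\[
v(E)=(r(E),c(E),s(E))=\operatorname{ch}(E)\sqrt{\operatorname{td}_Y}\ \in\ \bbQ\oplus\NS(Y)_\bbQ\oplus\bbQ .
\]
Serre duality holds for twisted sheaves, and the Riemann--Roch formula reads
\[
\chi(E,E')=-\langle v(E),v(E')\rangle,\qquad \langle(r,c,s),(r',c',s')\rangle=c\cdot c'-rs'-r's .
\]
If $E$ has rank zero, then $c(E)$ is its support cycle. A point has Mukai vector $e=(0,0,1)$. Changing the gerbe by the class of $D\in\NS(Y)$ gives an equivalent category of twisted sheaves and multiplies all Mukai vectors by $\exp(\pm D/p)$.

Let $N$ be the group generated by the vectors $v(E)$, and let $N_0\subset N$ be the subgroup of vectors of rank zero.

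\begin{lemma}\label{lem:N}
The map $c:N_0\to\NS(Y)$ is surjective with kernel $\bbZ e$.
\end{lemma}

\begin{proof}
Twisted sheaves of the same rank are generically isomorphic, so $N_0$ is generated by torsion sheaves. By Tsen's theorem, every integral curve carries a twisted sheaf of generic length one, and any two such sheaves are generically isomorphic. Hence $c$ maps $N_0$ onto $\NS(Y)$, and a linear combination of torsion sheaves is determined modulo $\bbZ e$ by its support cycle.

It remains to show that every principal divisor $\operatorname{div}(f)$ is the support cycle of a combination with Mukai vector zero. Let $E$ be a torsion-free twisted sheaf of minimal positive rank. The endomorphisms of its generic fiber form a division algebra over the function field of $Y$. This field is $C_2$, so $f$ is the reduced norm of some element $\delta$ of the division algebra. Since $\delta E\cong E$, the combination $[E/(E\cap\delta E)]-[\delta E/(E\cap\delta E)]$ has Mukai vector zero. Its support cycle is $\operatorname{div}(f)$.
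\end{proof}

We will use the following two results.

\begin{theorem}[Bragg \cite{Bragg}]\label{thm:bragg}
For every $\xi\in H^2(Y,\mu_p)$, the pair $(Y,\xi)$ lifts to a projective K3 surface with a class in $H^2(\mu_p)$ over a discrete valuation ring of mixed characteristic.
\end{theorem}

\begin{theorem}[Yoshioka {\cite[Theorem 3.16]{Yoshioka}}]\label{thm:yoshioka}
Let $S$ be a complex projective K3 surface and let $b\in H^2(S,\bbQ)$. Every integral class in $\exp(b)(\bbQ\oplus\NS(S)_\bbQ\oplus\bbQ)$ of positive rank and of square at least $-2$ is of the form $\exp(b)v(E)$, where $E$ is a torsion-free sheaf twisted by the gerbe attached to $b$.
\end{theorem}

Yoshioka's theorem is stated for primitive classes; the general case follows by taking direct sums.

\subsection{Moduli spaces}\label{sub:moduli}
Let $U$ be a smooth curve, let $\calA$ be a coherent $\calO_{X\times U}$-algebra, and let $H$ be ample on $X$. Gieseker stability of an $\calA$-module $M$ on a fiber is defined by means of the Hilbert polynomials $\chi(M\otimes H^n)$ and tested on $\calA$-submodules. Semistable modules with a given Hilbert polynomial have a coarse moduli scheme, quasi-projective over $U$, whose stable locus commutes with base change. This is \cite[Theorem 4.7]{Simpson} and, in positive characteristic, \cite[Theorem 1.1]{Langer}, applied to the filtration $\calO\subset\calA$. The moduli scheme is proper over $U$ by Langton's argument \cite[Theorem 2.B.1]{HL}, in which one replaces subsheaves by submodules.

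For untwisted sheaves, we recall the following.

\begin{theorem}\label{thm:K3moduli}
Let $u$ be a Mukai vector on a polarized K3 surface $(Y,H)$ over $k$. Assume that semistable sheaves with vector $u$ exist and that all of them are stable. Then their moduli space is smooth, projective, and connected of dimension $u^2+2$. It is a K3 surface if $u^2=0$.
\end{theorem}

In characteristic zero, this is due to Mukai \cite{Mukai}, \cite{Mukai2} and to Kaledin, Lehn, and Sorger \cite[Theorem 4.1]{KLS}. In characteristic $p$, one lifts $Y$ together with $H$ and the first Chern class of $u$; the relative moduli space over the lift is smooth and projective (see \cite[Section 3 and Appendix A]{LO}).

Suppose that $u$ is primitive, and that it has positive rank or non-zero Euler characteristic. Then semistability implies stability for all $H$ outside a locally finite union of hyperplanes (cf.\ \cite[Section 4.C]{HL}).

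\subsection{Brauer classes and differential forms}\label{sub:forms}
Let $W$ be a regular affine scheme of characteristic $p$ with finite Frobenius morphism. Let $Z^1\subset\Omega^1$ be the sheaf of closed forms, and let $C$ be the Cartier operator. The exact sequences of \'etale sheaves
\[
0\to\bbG_m\xrightarrow{\ p\ }\bbG_m\xrightarrow{\dlog}\nu\to0,\qquad 0\to\nu\to Z^1\xrightarrow{1-C}\Omega^1\to0
\]
give a surjection $\Omega^1(W)\to\Br(W)[p]$ that is compatible with pull-back. We say that a form \emph{represents} its image. If $W$ is the spectrum of a field, the kernel is $(1-C)Z^1$ (see \cite[Section 9.2]{GS}).

\section{Ramification along a K3 fiber}\label{sec:ram}

In this section, $\calX\to U$ is a smooth projective family of K3 surfaces over a smooth curve with function field $K$. We fix a closed point $0\in U$ with local parameter $h$, and we shrink $U$ around $0$ whenever necessary. Let $X_0$ be the fiber over $0$ and let $\kappa=k(X_0)$. Let $\calO_L\cong\kappa[[h]]$ be the completed local ring of $\calX$ at the generic point of $X_0$, with field of fractions $L$. A class in $\Br(L)$ is \emph{ramified} if it does not come from $\Br(\calO_L)$. A class in $\Br(X_K)$ is ramified if its image in $\Br(L)$ is.

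The invariant that we use is Kato's refined Swan conductor \cite{Kato}. The fact that it yields global differential forms on the special fiber is also due to Kato, and it is exploited in mixed characteristic by Bright and Newton \cite{BN}. We prove the few properties that we need.

Let $\Omega^i(\log)\subset\Omega^i_L$ be the $\calO_L$-lattice of forms with logarithmic poles. The \emph{order} of a form is the smallest $n\ge0$ such that it lies in $h^{-n}\Omega^i(\log)$. A one-form can be expanded as
\begin{equation}\label{eq:expansion}
\theta=\sum_{i\le n}h^{-i}(\eta_i+\varphi_i\dlog h),\qquad \eta_i\in\Omega^1_\kappa,\quad\varphi_i\in\kappa .
\end{equation}
The differential preserves the degree in $h$. If $\theta$ is closed, then every term is closed, and the terms with $p\nmid i$ are exact. For $p\mid i$, we have $\varphi_i=\psi_i^p$, and $C$ sends the $i$-th term to $h^{-i/p}(C\eta_i+\psi_i\dlog h)$. In particular, $C\theta$ has order at most $n/p$.

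We call a one-form $\theta$ \emph{reduced} if $\theta$ and $d\theta$ have the same order $n\ge1$.

\begin{lemma}\label{lem:reduced}
Let $\theta$ be reduced of order $n$, and let $\theta'$ represent the same class in $\Br(L)$. Then:
\begin{enumerate}
\item $\theta'$ has order at least $n$. In particular, the class is ramified.
\item If $\theta'$ is reduced, then it has order $n$, and $d\theta-d\theta'$ has order less than $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\theta-\theta'=z-Cz$ with $z$ closed. If this form has order $l\ge1$, then $z$ has order $l$, and $d(z-Cz)=-dCz$ has order at most $l/p$. Hence $\theta-\theta'$ is not reduced. This gives the first assertion of (1). The second follows because an unramified class killed by $p$ is represented by a regular form. If $\theta'$ is reduced, then the orders agree by symmetry, and (2) again follows from the fact that $\theta-\theta'$ is not reduced.
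\end{proof}

\begin{proposition}\label{prop:ram}
Let $\alpha\in\Br(X_K)$ be ramified and killed by $p$. Then $\alpha$ remains ramified over every finite extension $L'/L$ with residue field $\kappa$. In particular, $\alpha$ has order $p$ in $\Br(X_{\bar K})$.
\end{proposition}

\begin{proof}
We may assume that $\alpha$ is defined on $\calX\setminus X_0$. Cover $X_0$ by affine open subsets $W\subset\calX$, and write $W\cap X_0=\Spec A$. By smoothness, the completion of $W$ along $\Spec A$ has coordinate ring $A[[h]]$. By Section \ref{sub:forms}, applied to $W\setminus X_0$, the class $\alpha$ is represented over $L$ by a form \eqref{eq:expansion} with $\eta_i\in\Omega^1_A$ and $\varphi_i\in A$.

If this form has positive order and is not reduced, then its leading term $z$ is closed. Subtracting $z-Cz$ lowers the order and keeps the coefficients regular. So we may assume that the representative $\theta_W$ is reduced or has order zero. By Lemma \ref{lem:reduced}, the same alternative holds for all $W$.

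Suppose that the $\theta_W$ have order zero. Two of them differ by $z-Cz$ with $z$ closed of order zero, so their residues differ by $\psi^p-\psi$ for some $\psi\in\kappa$. The residue of $\theta_W$ is regular on $W\cap X_0$. Hence the residues define an Artin--Schreier extension of $\kappa$ that is \'etale over $X_0$, and therefore trivial. After subtracting a form $(1-C)(\psi^p\dlog h)$, we obtain a representative without residue, that is, a regular form on $\calO_L$. This contradicts the assumption that $\alpha$ is ramified.

Thus, the $\theta_W$ are reduced of a common order $n$. By Lemma \ref{lem:reduced} (2), the reductions of the forms $h^nd\theta_W$ glue to a non-zero global section $\omega$ of the middle term of the residue sequence
\[
0\to\Omega^2_{X_0}\to\Omega^2_{\calX}(\log X_0)|_{X_0}\to\Omega^1_{X_0}\to0 .
\]
Since $H^0(X_0,\Omega^1_{X_0})=0$, the section $\omega$ is a two-form on $X_0$.

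Now let $L'/L$ have residue field $\kappa$ and ramification index $a$. Pull-back induces a map on logarithmic two-forms modulo the maximal ideals, and this map is the identity on the subspaces $\Omega^2_\kappa$. It therefore does not kill $\omega$. Hence the pull-back of $\theta_W$ is reduced of order $an$, and $\alpha$ is ramified over $L'$ by Lemma \ref{lem:reduced} (1). Finally, the base change of $\calX$ along any finite cover of $U$ by a smooth curve gives such an extension $L'$. So no finite extension of $K$ kills $\alpha$.
\end{proof}

\begin{corollary}\label{cor:residue}
Let $\alpha$ be as in Proposition \ref{prop:ram}, and let $D$ be a central simple $L$-algebra of degree $p$ and class $\alpha$. Then $D$ is a division algebra, and its valuation ring $\Lambda$ satisfies $\Lambda/h\Lambda\cong\kappa^{1/p}$.
\end{corollary}

\begin{proof}
The algebra $D$ is non-split of prime degree, so it is a division algebra. Since $L$ is complete, its valuation extends to $D$, and $\Lambda$ is the unique maximal order, free of rank $p^2$ over $\calO_L$ \cite[Sections 12--13]{Reiner}.

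Let $\Pi$ be a uniformizer of $\Lambda$. If its valuation were smaller than that of $h$, then $L(\Pi)$ would be a totally ramified extension of degree $p$ that splits $D$. This is excluded by Proposition \ref{prop:ram}. Thus $\bar\Lambda=\Lambda/h\Lambda$ is a division algebra of dimension $p^2$ over $\kappa$. Its center is larger than $\kappa$, for otherwise $\Lambda$ would be an Azumaya algebra. As its dimension over the center is a square, $\bar\Lambda$ is a field.

Every element of $\Lambda$ satisfies its reduced characteristic polynomial, so every element of $\bar\Lambda$ has degree at most $p$ over $\kappa$. If some $x\in\bar\Lambda\setminus\kappa$ were separable, then $\bar\Lambda=\kappa(x,y)$ for any $y\notin\kappa(x)$, and the primitive element theorem would give an element of degree $p^2$. Hence $\bar\Lambda\subseteq\kappa^{1/p}$. Both fields have degree $p^2$ over $\kappa$, so they are equal.
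\end{proof}

\section{The rigid bundle $V$}\label{sec:V}

Corollary \ref{cor:residue} describes the limit at the generic point of $X_0$. To control it at all points, we need an Azumaya algebra whose Euler characteristic is as large as possible.

\begin{proposition}\label{prop:V}
Let $Y$ be a supersingular K3 surface over an algebraically closed field, and let $\beta\in\Br(Y)$ have order $p$. Then:
\begin{enumerate}
\item For every $D\in\NS(Y)$, there is a torsion-free twisted sheaf $E_D$ of rank $p$ with $c(E_D)=D$, such that $v(E_D)^2$ is even and $-2\le v(E_D)^2\le 2p-4$.
\item There is a locally free twisted sheaf $V$ of rank $p$ with $v(V)^2=-2$. It is simple, and $\Ext^1(V,V)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
To prove (1), we may change the gerbe and assume $D=0$. Lift $Y$ and the gerbe to a complete discrete valuation ring $R$ by Theorem \ref{thm:bragg}. By the Lefschetz principle, we may treat the geometric generic fiber as a complex surface $S$, with the gerbe attached to $b=\xi/p$ for some $\xi\in H^2(S,\bbZ)$. For $a\in\bbZ$, the integral class
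\[
(p,\xi,a)=\exp(b)\,(p,\,0,\,a-\xi^2/2p)
\]
has even square $\xi^2-2pa$. Choose $a$ such that this square lies between $-2$ and $2p-4$. By Theorem \ref{thm:yoshioka}, the class comes from a torsion-free twisted sheaf of rank $p$ with $c=0$. After a finite extension of $R$, this sheaf is defined on the generic fiber.

Choose a reflexive extension of its double dual over $R$, and take the largest subsheaf that extends the given sheaf. The special fiber of the reflexive sheaf is torsion-free, and the quotient by the subsheaf is $R$-flat. So the special fiber $E_0$ of the subsheaf is torsion-free as well. The rank, the class $c$, and $\chi(E,E)$ are constant in flat families, which proves (1).

To prove (2), put $u=v(E_0)$. By Lemma \ref{lem:N} and Section \ref{sub:twisted}, there are $w_1,w_2\in N_0$ such that the Gram determinant of $c(w_1),c(w_2)$ is prime to $p$. For $w=x_1w_1+x_2w_2$, we have
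\[
\tfrac12(u+w)^2=\tfrac12u^2+\langle u,w\rangle+\tfrac12c(w)^2 .
\]
Modulo $p$, this is a polynomial in $x_1,x_2$ with non-degenerate quadratic part, so it takes every value in $\mathbb{F}_p$. Choose $w$ with $(u+w)^2\equiv-2\pmod{2p}$, and put $V=E_{c(w)}$. By Lemma \ref{lem:N}, we have $v(V)=u+w+je$ for some $j\in\bbZ$. Therefore $v(V)^2\equiv-2\pmod{2p}$, and the bounds in (1) give $v(V)^2=-2$.

Since all ranks are divisible by $p$, a non-zero map between torsion-free twisted sheaves of rank $p$ is injective. Hence every such sheaf $E$ is simple, and
\[
v(E)^2=\dim\Ext^1(E,E)-2\ge-2 .
\]
If $V$ has colength $l$ in its double dual, the Mukai vector of the double dual has square $-2-2pl$. Thus $l=0$. So $V$ is locally free, and $\Ext^1(V,V)=0$.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $K$ be the function field of a curve over $k$, and let $Y$ be a geometrically supersingular K3 surface over $K$ such that the Galois group acts trivially on $\NS(Y_{\bar K})$. Let $\beta\in\Br(Y)$ be killed by $p$ and non-zero on $Y_{\bar K}$. Then the bundle $V$ of Proposition \ref{prop:V} is defined over $K$.
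\end{lemma}

\begin{proof}
Choose the gerbe over $K$. Simple twisted sheaves form a $\bbG_m$-gerbe over an algebraic space locally of finite type over $K$ \cite{Lieblich}. The tangent space at $V$ is zero, so the point $[V]$ is separable over $K$.

A Galois conjugate $V^g$ has the same Mukai vector as $V$. Hence $\chi(V,V^g)=2$, and by Serre duality there is a non-zero map between $V$ and $V^g$ in one of the two directions. It is injective, and its cokernel has Mukai vector zero, so it is an isomorphism. Thus $[V]$ is a $K$-point. The obstruction to lifting it to a sheaf lies in $\Br(K)$, which vanishes by Tsen's theorem.
\end{proof}

\section{The algebra $\calA$}\label{sec:A}

We use the notation of Section \ref{sec:ram}, and we write $F:X_0'\to X_0$ for the Frobenius morphism of $X_0'=X_0^{(1/p)}$.

\begin{theorem}\label{thm:order}
Assume that $X_{\bar K}$ is supersingular and that the Galois group acts trivially on $\NS(X_{\bar K})$. Let $\alpha\in\Br(X_K)$ be ramified and killed by $p$. After shrinking $U$, there is an $\calO_\calX$-algebra $\calA$, locally free of rank $p^2$, such that:
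\begin{enumerate}
\item $\calA$ is an Azumaya algebra of class $\alpha$ on $\calX\setminus X_0$.
\item $\calA/h\calA\cong F_*\calO_{X'_0}$.
\item There is an $m\ge1$ such that $[\calA,\calA]\subseteq h^m\calA$, and $\{a,b\}=h^{-m}[a,b]\bmod h$ is a nowhere degenerate Poisson bracket on $X_0'$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{prop:ram} and Lemma \ref{lem:descent}, there is a locally free twisted sheaf $V$ of rank $p$ on $X_K$ with $\chi(V,V)=2$. After shrinking $U$, the algebra $\sEnd(V)$ extends to an Azumaya algebra $\calB$ of class $\alpha$ on $\calX\setminus X_0$. Let $\Lambda$ be the valuation ring of $\calB\otimes L$, as in Corollary \ref{cor:residue}.

Let $\calA$ be the extension of $\calB$ whose sections on an open set meeting $X_0$ are those sections of $\calB$ that lie in $\Lambda$. It is a sheaf of algebras. It is coherent, being the reflexive hull of any coherent extension of $\calB$ whose completed stalk at the generic point of $X_0$ is $\Lambda$. It is torsion-free, hence flat over $U$.

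If a section $a$ of $\calA$ lies in $h\Lambda$, then $a/h$ is again a section of $\calA$. So $\calA/h\calA$ is a subalgebra of the constant sheaf $\Lambda/h\Lambda=\kappa^{1/p}$. It is finite over $\calO_{X_0}$, and $X_0'$ is the normalization of $X_0$ in $\kappa^{1/p}$. This gives an inclusion
\begin{equation}\label{eq:incl}
\calA/h\calA\subseteq F_*\calO_{X_0'} .
\end{equation}
Let $H$ be relatively ample. By flatness and the Riemann--Roch formula,
\[
\chi(\calA/h\calA\otimes H^n)=\chi(V,V\otimes H^n)=2+\tfrac12p^2n^2H^2 .
\]
On the other hand, $X_0'$ is a K3 surface and $(F^*H)^2=p^2H^2$, so that
\[
\chi(F_*\calO_{X_0'}\otimes H^n)=\chi(X_0',F^*H^n)=2+\tfrac12p^2n^2H^2 .
\]
The cokernel of \eqref{eq:incl} therefore has Hilbert polynomial zero. This proves (2). Since $\calA$ is flat over $U$ and $F_*\calO_{X_0'}$ is locally free, $\calA$ is locally free.

Finally, $\calA$ is not commutative, whereas $\calA/h\calA$ is. Hence there is a largest $m\ge1$ with $[\calA,\calA]\subseteq h^m\calA$. The formula in (3) defines a non-zero alternating $k$-linear biderivation of $\calO_{X_0'}$, that is, a non-zero section of $\wedge^2T_{X_0'}\cong\calO_{X_0'}$. Such a section vanishes nowhere.
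\end{proof}

\begin{corollary}\label{cor:twistor}
The class $\alpha\in\Br(X\times\bbA^1)$ of the universal twistor family is ramified at infinity. Hence there is an algebra $\calA$ with Properties (1)--(3) of Theorem \ref{thm:main}.
\end{corollary}

\begin{proof}
Put $\kappa=k(X)$, and restrict $\alpha$ to $\bbA^1_\kappa$. If $\alpha$ were unramified at infinity, this restriction would extend to a class in $\Br(\bbP^1_\kappa)$. This group equals $\Br(\kappa)$ for every field $\kappa$ \cite[Theorem 6.1.3]{CTS}. All the $\alpha_t$ would then agree in $\Br(\kappa)$, and hence in its subgroup $\Br(X)$. This is absurd. Since $\NS(X_{\bar K})=\NS(X)$, Theorem \ref{thm:order} applies to the family $X\times\bbP^1\to\bbP^1$ at $\infty$.
\end{proof}

\section{Twistor families at infinity}\label{sec:families}

We return to the setting of the introduction. Fix $V$ and $\calA$ as in the proof of Theorem \ref{thm:order}, and put $v_0=v(V)$. The functor $E\mapsto\sHom(V,E)$ identifies twisted sheaves on the generic fiber with $\calA$-modules. The functor $F_*$ identifies sheaves on $X'$ with $\calA$-modules on the fiber at infinity.

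\subsection{Specialization of Mukai vectors}
As abstract schemes, $X'=X$. We use this to identify $\NS(X')$ with $\NS(X)$, and then both $F^*$ and $F_*$ act as multiplication by $p$. Since $N=\bbZ v_0\oplus N_0$, we can define $\spe:N\to N'$ by
\[
\spe(rv_0+w)=\bigl(r,\ c(w),\ r-\langle v_0,w\rangle\bigr),\qquad r\in\bbZ,\quad w\in N_0 .
\]

\begin{lemma}\label{lem:sp}
The map $\spe$ has the following properties.
\begin{enumerate}
\item Let $E$ be a twisted sheaf on $X_{\bar K}$ and $G$ a sheaf on $X'$. Then $\sHom(V,E)$ and $F_*G$ have the same rank, first Chern class, and Euler characteristic if and only if $v(G)=\spe(v(E))$.
\item $\spe$ is an isometric embedding of index $p$, and $\spe(e)=(0,0,p)$.
\item If $v$ is primitive and $v\notin\bbZ e+pN$, then $\spe(v)$ is primitive.
\end{enumerate}
\end{lemma}

\begin{proof}
If $v(E)=rv_0+w$, the three invariants of $\sHom(V,E)$ are $p^2r$, $pc(w)$, and $2r-\langle v_0,w\rangle$. If $v(G)=(r',c',s')$, those of $F_*G$ are $p^2r'$, $pc'$, and $r'+s'$. This gives (1).

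Both $(rv_0+w)^2$ and $\spe(rv_0+w)^2$ are equal to $c(w)^2-2r^2+2r\langle v_0,w\rangle$. We have $\spe(e)=(0,0,p)$ because $\langle v_0,e\rangle=-p$. By Lemma \ref{lem:N}, the map $\spe$ induces an isomorphism $N/\bbZ e\to N'/\bbZ(0,0,1)$. This gives (2).

For (3), suppose that $\spe(v)=\ell u$ with $\ell$ prime. Write $u=\spe(y)+(0,0,a)$ with $y\in N$. Then $pv=\ell(py+ae)$. Since $v$ is primitive, we must have $\ell=p$, and hence $v=py+ae$.
\end{proof}

\begin{proposition}\label{prop:unique}
Every locally free algebra $\calA_1$ with Properties (1) and (2) of Theorem \ref{thm:main} is Morita equivalent to $\calA$ over a neighborhood of $\infty$.
\end{proposition}

\begin{proof}
On $X_K$, we have $\calA_1=\sEnd(V_1)$ for a locally free twisted sheaf $V_1$ of rank $p$, and $\chi(V_1,V_1)=\chi(\calO_{X'})=2$. The completed stalk $\Lambda_1$ of $\calA_1$ at the generic point of $X\times\{\infty\}$ is the valuation ring of $\calA_1\otimes L$, because $\Lambda_1/h\Lambda_1$ is a field.

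Choose a $\Lambda$-lattice in $\sHom(V,V_1)\otimes L$. It is free of rank one, so its endomorphism ring is a maximal order, and hence equals $\Lambda_1$. As in the proof of Theorem \ref{thm:order}, this lattice defines a reflexive $(\calA_1,\calA)$-bimodule $\calP$ extending $\sHom(V,V_1)$. The quotient $\calP/h\calP$ is a torsion-free sheaf of rank one on $X'$. By Lemma \ref{lem:sp}, its Mukai vector has square $v(V_1)^2=-2$, so it is a line bundle. By Nakayama's lemma, $\calP$ is locally free of rank one over $\calA$ near $X\times\{\infty\}$. The map $\calA_1\to\sEnd_\calA(\calP)$ is an isomorphism in codimension one between locally free sheaves, so it is an isomorphism.
\end{proof}

\subsection{Limits of moduli spaces}
Let $H$ be ample on $X$, and let $v\in N$. Let $\calM(v)\to U$ be the moduli scheme of $H$-semistable $\calA$-modules with the rank, first Chern class, and Euler characteristic attached to $v$ in Lemma \ref{lem:sp} (1). By Section \ref{sub:moduli}, it is projective over $U$. Its generic fiber $M_K(v)$ parametrizes twisted sheaves $E$ with Mukai vector $v$ that are semistable with respect to the polynomials $\chi(V,E\otimes H^n)$.

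\begin{theorem}\label{thm:moduli}
Let $v\in N$ be primitive, with $v\notin\bbZ e+pN$. If $v$ has rank zero, assume that $\langle v_0,v\rangle\ne0$. For every $H$ outside a locally finite union of hyperplanes such that $M_K(v)$ is non-empty, the following hold after shrinking $U$:
\begin{enumerate}
\item $\calM(v)\to U$ is smooth and projective, and it parametrizes only stable modules.
\item Its fiber at infinity is the moduli space of $F^*H$-stable sheaves on $X'$ with Mukai vector $\spe(v)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:sp}, the modules at infinity are the $F^*H$-semistable sheaves on $X'$ with the primitive Mukai vector $\spe(v)$. In rank zero, their Euler characteristic is $-\langle v_0,v\rangle\ne0$. So, for $H$ outside a locally finite union of hyperplanes, all of them are stable. This proves (2). The strictly semistable locus is closed and misses the fiber at infinity, so it disappears after shrinking $U$.

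Put $d=v^2+2=\spe(v)^2+2$. For a stable twisted sheaf $E$, the trace $\Ext^2(E,E)\to H^2(\calO)$ is an isomorphism by Serre duality. So $M_K(v)$ is smooth of dimension $d$, by the usual argument \cite[Theorem 4.5.4]{HL}. Let $Z\subseteq\calM(v)$ be the closure of one of its components. Then $Z$ has dimension $d+1$ and, by properness, it meets the fiber $\calM(v)_\infty$.

Let $x$ be a closed point of $Z\cap\calM(v)_\infty$. By Theorem \ref{thm:K3moduli}, the fiber $\calM(v)_\infty$ is smooth of dimension $d$. Hence the completed local ring of $\calM(v)$ at $x$ is a quotient of $k[[h,z_1,\dots,z_d]]$. Since it has dimension at least $d+1$, it is equal to this ring. Thus $\calM(v)$ is smooth over $U$ at $x$, and it coincides with $Z$ near $x$.

It follows that $Z\cap\calM(v)_\infty$ is open and closed in $\calM(v)_\infty$, which is connected by Theorem \ref{thm:K3moduli}. So $\calM(v)\to U$ is smooth along the entire fiber at infinity, and (1) follows after shrinking $U$.
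\end{proof}

\begin{remark}\label{rem:comparison}
We add some comments on the relation to \cite{BL}.
\begin{enumerate}
\item The Hilbert polynomial used in \cite{BL} does not involve $V$. In positive rank, this makes no difference for $H$ off the walls. Indeed, a subsheaf of equal slope then has the same $c/r$, and both stability conditions compare $s/r$. So, for $v^2=0$, the family $\calM(v)$ can be glued to the twistor family over $\bbA^1$, giving a smooth proper family over $\bbP^1$. The stack of stable modules extends its Brauer class.
\item For $v\in\bbZ e+pN$, the vector $\spe(v)$ is divisible by $p$, and we make no claim about $\calM(v)$. The case $v=e$ shows that the Brauer class need not extend. Whenever the underlying surfaces of a marked twistor family have been extended to a smooth projective family, Theorem \ref{thm:order} still applies: the class is unramified, or the limit is described by a quantization.
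\end{enumerate}
\end{remark}

\begin{example}
Let $v$ have rank $p$, with $v^2=2n-2\ge0$. Then $v$ is the Mukai vector of a subsheaf of finite colength in one of the sheaves $E_D$ of Proposition \ref{prop:V}, so $M_K(v)$ is non-empty. The vector $\spe(v)$ has rank one, and therefore the fiber at infinity is the Hilbert scheme of $n$ points on $X'$. Thus $\calM(v)$ is a family of Hilbert schemes of a noncommutative K3 surface, analogous to those of noncommutative planes in \cite{NS}. For $n=1$, it is a twistor family whose fiber at infinity is $X'$ itself.
\end{example}

\subsection{Limits of genus one fibrations}

\begin{proof}[Proof of Theorem \ref{thm:AT}]
Let $f$ be the class of a fiber of $\pi$, and let $v$ be the Mukai vector of a twisted line bundle on a smooth fiber. Then $c(v)=f$ is primitive, so $v$ is primitive and does not lie in $\bbZ e+pN$. Twisted line bundles with vector $v$ on the generic fiber of $\pi$ form the torsor attached to $\alpha$ \cite[Section 4.3]{BL}. Since $\pi$ has a section, replacing $v$ by $v+e$ does not change this torsor. We may therefore assume that $\chi=-\langle v_0,v\rangle$ is non-zero. Line bundles on smooth fibers are stable, so Theorem \ref{thm:moduli} applies for general $H$. Put $\calM=\calM(v)$.

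Write $\pi':X'\to B'$ for the inverse Frobenius twist of $\pi$, and $F_B:B'\to B$ for the Frobenius morphism. The fiber $\calM_\infty$ parametrizes stable sheaves on $X'$ with Mukai vector $(0,f,\chi)$. It is a K3 surface by Theorem \ref{thm:K3moduli}. It is birational over $B'$ to $\Pic^\chi_{X'/B'}$, and hence to $X'$, because $\pi'$ has a section. Birational K3 surfaces are isomorphic, which proves (1). The generic fiber of $\calM$ is then also a K3 surface, so it is the relatively minimal model of the torsor.

Every module parametrized by $\calM$ is supported over a single point of $B$. A local coordinate $z$ on $B$ at this point is central in $\calA$, so it acts by an endomorphism on an \'etale local universal family. As the modules are simple, this endomorphism is multiplication by a function on $\calM$. These functions define a morphism $\calM\to B$ that extends the genus one fibration of the generic fiber. On a sheaf supported on the fiber of $\pi'$ over $b'$, the coordinate $z$ acts by $z(F_B(b'))$. Hence the morphism restricts to $F_B\circ\pi'=\pi\circ F$ on $\calM_\infty$. This proves (2).
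\end{proof}

\end{document}
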